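\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hm}{\widehat{\mathfrak{m}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tm}{\widetilde{m}}
\newcommand{\ttau}{\widetilde{\tau}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\oP}{\overline{P}}
\newcommand{\oQ}{\overline{Q}}
\newcommand{\oN}{\overline{N}}
\newcommand{\Ad}{\operatorname{Ad}}
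\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\der}{\mathrm{der}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{egn}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\title{Formal degrees and cyclic base change: the case of twisted Levi subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a cyclic extension of $p$-adic fields of degree $n$. For a reductive group of any type, we prove a degree formula for the Shintani descent of parabolic induction from a regular elliptic twisted Levi subgroup. The formula says that formal degrees are multiplied by the $n$-th root of the Plancherel measure. There is no condition on $p$, on the ramification of $E/F$, or on the depth.

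Granting the expected character identities for $L$-packets, we deduce that the Hiraga--Ichino--Ikeda conjecture for supercuspidal parameters reduces to the parameters that stay discrete over every abelian extension. Under the same hypothesis, the conjecture follows for all parameters that become toral over an abelian extension. These include wild parameters of $F_4$ and $E_8$ for $p=2,3,5$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The goal of this paper is to compute formal degrees on reductive $p$-adic groups of arbitrary type, including wildly ramified cases. Hiraga, Ichino and Ikeda \cite{HII08} conjectured that a formal degree is an explicit multiple of the adjoint $\gamma$-factor at $0$.

One way to approach this is to compare two groups. Gan and Ichino \cite{GI14}, and Kakuhama \cite{Kak20} for quaternionic dual pairs, showed that a theta lift of almost equal rank multiplies the formal degree by a standard $\gamma$-factor, up to an explicit constant. This $\gamma$-factor belongs to the quotient of the two adjoint representations. Another method, used in \cite{HII08}, \cite{BP25} and \cite{Tak26a}, follows Shahidi \cite{Sha92} and studies residues of intertwining operators on a larger group. Both methods need an auxiliary group that exists only in special types, and neither is available for $E_8$.

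We prove a comparison that needs no auxiliary group. It relates a group to a twisted Levi subgroup, and it passes through cyclic base change. Over a finite field, Shintani descent turns Harish-Chandra induction into Deligne--Lusztig induction, as was found by Asai and by Digne and Michel (see \cite{DM85}). Our main theorem is the $p$-adic counterpart of the degree formula for that induction.

The proof constructs twisted pseudo-coefficients supported near a transversal slice to the conjugacy classes. The slice is of the kind studied by Steinberg \cite{Ste65}, Sevostyanov \cite{Sev11}, and He and Lusztig \cite{HL12}. Its elements of order $n$ all lie in the Levi subgroup, so the orbital integral that computes the degree can be evaluated exactly. No theory of types is used.

\subsection{The degree formula}

Let $F$ be a finite extension of $\Q_p$, and let $\psi$ be a non-trivial additive character of $F$. Let $G_0$ be a connected reductive group over $F$ with anisotropic center. Let $E/F$ be a cyclic extension of degree $n\geq2$, let $\theta$ generate its Galois group, and put $\psi_E=\psi\circ\tr_{E/F}$. Put $G=G_0(E)$ and $\tG=G\theta\subset G\rtimes\langle\theta\rangle$.

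If $x\in\tG$ satisfies $x^n=1$, its centralizer $G_x$ is the group of $F$-points of an inner form of $G_0$. For example, $G_\theta=G_0(F)$. A virtual character $\Theta$ of $\tG$ has a local expansion at $x$ \cite{Clo87}. Let $c_x(\Theta)$ be its constant term, that is, the coefficient of the zero orbit. We define
\[
\deg_x\Theta=(-1)^{r(G_x)}\cdot\deg(\mathrm{St}_{G_x})\cdot c_x(\Theta),
\]
where $r$ is the $F$-rank and $\mathrm{St}$ is the Steinberg representation. The same definition, applied at the identity to the character of a square-integrable representation, gives its formal degree. Thus $\deg_\theta\Theta$ is the formal degree of the Shintani descent of $\Theta$.

Let $M_0\subset G_0$ be an $F$-subgroup such that $M=M_0(E)$ is a proper Levi subgroup of $G$. We assume that $M$ is \emph{regular elliptic} (Definition \ref{regular}). When $M_0$ is a torus split by $E$, this means that $\theta$ acts on its cocharacters as an elliptic element of order $n$ that is regular in the sense of Springer \cite{Spr74}.

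Let $\tau$ be an irreducible supercuspidal representation of $M$ with a unitary extension $\ttau$ to $\tM=M\theta$. Suppose that the Plancherel measure $\mu(\tau)$ is non-zero. The normalized intertwining operator extends the parabolic induction of $\tau$ to $\tG$. We denote the character of this extension by $\Theta_{\ttau}$ (see \S\ref{twisted}).

\begin{thm}\label{main}
Use the canonical measures attached to $\psi$ over $F$ and to $\psi_E$ over $E$. For every $x\in\tG$ with $x^n=1$, we have
\[
\deg_x\Theta_{\ttau}=\mu(\tau)^{1/n}\sum_{x'}\deg_{x'}(\tr\ttau).
\]
Here $x'$ runs over the $M$-conjugacy classes in $\tM$ that are $G$-conjugate to $x$.
\end{thm}

\subsection{Characters attached to tori}

For tori the right-hand side is an adjoint $\gamma$-factor. Let $G_0$ be split, semisimple and simply connected. Let $T\subset G_0$ be a maximal torus that is split by $E$ and regular elliptic. Let $\tau$ be a character of $T(E)$ that factors through the norm to $T(F)$, and assume that $\tau\circ\alpha^\vee\neq1$ for every root $\alpha$. Extend $\tau$ by $\ttau(\theta)=1$, and put
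\[
\mathrm{ad}_\tau=(X^*(T)\otimes\C)\oplus\bigoplus_{\alpha\bmod\theta}\Ind_{W_E}^{W_F}(\tau\circ\alpha^\vee).
\]
This is the adjoint representation of any parameter that restricts to $\tau$ on $W_E$ and acts on $\widehat T$ by the Galois action of $T$.

\begin{thm}\label{tori}
There is an elliptic tempered virtual character $\sum_\pi a_\pi\tr\pi$ of $G_0(F)$, with complex coefficients, that has the following properties.
\begin{enumerate}
\item Its value at an elliptic strongly regular norm is the average of $\Theta_{\ttau}$ over the conjugacy classes with that norm.
\item We have
\[
\sum_{\pi\ \text{square-integrable}}a_\pi\deg\pi=|\gamma(0,\mathrm{ad}_\tau,\psi)|.
\]
\end{enumerate}
\end{thm}

Theorems \ref{main} and \ref{tori} are unconditional. The torus may be wildly ramified, and $\tau$ may have any depth and a non-trivial stabilizer in the Weyl group.

\subsection{The formal degree conjecture}

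Let $\pi$ be a square-integrable representation of $G_0(F)$ with Langlands parameter $(\phi,\eta)$. Let $C_\phi$ be the centralizer of $\phi$ in $\widehat G_0$, and let $\hg$ be the Lie algebra of $\widehat G_0$. The conjecture of \cite{HII08} reads
\begin{equation}\label{HII}
\deg\pi=\frac{\dim\eta}{\#C_\phi}\,|\gamma(0,\Ad\circ\phi,\psi)|.
\end{equation}

It is known for inner forms of $\mathrm{GL}_N$ \cite{HII08}, for special orthogonal, symplectic and unitary groups (\cite{ILM17}, \cite{BP21}, \cite{BP25}), for the inner forms of $\mathrm{Sp}_4$ and $\mathrm{GSp}_4$ \cite{Kak20}, and for $G_2$ (\cite{Tak26a}, \cite{Tak26b}). For general groups there are results on unipotent representations \cite{FOS22}, on tame non-singular supercuspidal representations (\cite{Sch24}, \cite{Oha23}), and on principal series \cite{Ric26}. These do not cover the wild supercuspidal parameters of the larger exceptional groups.

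We call $\phi$ \emph{supercuspidal} if it is discrete and trivial on $\mathrm{SL}_2(\C)$. The statement \eqref{HII} presupposes the local Langlands correspondence. As in \cite{Tak26a}, we assume the character identities expected of that correspondence. The precise assumptions are collected in Hypothesis \ref{hyp}.

\begin{thm}\label{fdc}
Assume Hypothesis \ref{hyp}, and let $\phi$ be a supercuspidal parameter of $G_0$.
\begin{enumerate}
\item Suppose that $\hg_{\der}$ has a one-dimensional subrepresentation of $W_F$. Then \eqref{HII} for $\phi$ is equivalent to \eqref{HII} for a supercuspidal parameter $\phi_0$ of a proper twisted Levi subgroup.
\item Suppose that the commutator subgroup of $W_F$ acts trivially on some Cartan subalgebra of $\hg_{\der}$. Then \eqref{HII} holds for $\phi$. In particular, it holds whenever $\Ad\circ\phi$ has abelian image.
\end{enumerate}
\end{thm}

Part (2) applies to parameters whose image is a Jordan subgroup $(\Z/5\Z)^3$ or $(\Z/2\Z)^5$ of $E_8$, or $(\Z/3\Z)^3$ of $F_4$ (Example \ref{jordan}).

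We do not prove the whole conjecture. Hypothesis \ref{hyp} is open for general groups, and parameters that are non-trivial on $\mathrm{SL}_2(\C)$ are not treated. The reduction also stops when $\hg_{\der}$ has no one-dimensional subrepresentation.

\subsection{Structure of this paper}

In \S\S\ref{levi}--\ref{measures} we fix a parabolic subgroup adapted to $\theta$ and normalize the measures. In \S\ref{twisted} we recall the harmonic analysis that we need. The geometric half of the proof is in \S\ref{slice}, and the spectral half is in \S\ref{pseudo}. Theorems \ref{main}, \ref{tori} and \ref{fdc} are proved in \S\ref{bc}, \S\ref{sectori} and \S\ref{secfdc} respectively.

\section{Regular elliptic Levi subgroups}\label{levi}

In \S\S\ref{levi}--\ref{pseudo} we work in a more general setting. We let $G$ be the group of $F$-points of any connected reductive group, and we let $\theta$ be an $F$-automorphism with $\theta^n=1$, where $n\geq2$. We put $\tG=G\theta\subset G\rtimes\Z/n\Z$. The setting of the introduction is the case of $\operatorname{Res}_{E/F}G_0$.

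Let $M\neq G$ be a $\theta$-stable Levi subgroup, and put $\tM=M\theta$. Let $A_M$ be its split center, put $\fa_M=X_*(A_M)\otimes\R$, and put $W(M)=N_G(M)/M$. Let $\Sigma$ be the set of roots of $A_M$ in $\fg$. We write
\[
\fg=\fm\oplus\fq,\qquad \fq=\bigoplus_{\alpha\in\Sigma}\fg_\alpha,\qquad d_\alpha=\dim_F\fg_\alpha.
\]

\begin{df}\label{regular}
We call $M$ regular elliptic if $\fa_M^\theta=0$ and there is $v\in\fa_M\otimes\C$ such that $\theta v=e^{-2\pi i/n}v$ and $\alpha(v)\neq0$ for all $\alpha\in\Sigma$.
\end{df}

The vector $v$ exists if all eigenvalues of $\theta$ on $\fa_M/\fa_G$ are primitive $n$-th roots of unity. Indeed, a rational linear form that vanishes on one eigenspace then vanishes on all of them.

From now on $M$ is regular elliptic. We scale $v$ so that no $\alpha(v)$ is real. Since $(\theta\alpha)(v)=e^{2\pi i/n}\alpha(v)$, every $\theta$-orbit in $\Sigma$ has $n$ elements.

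Let $P=MN$ be the parabolic subgroup whose roots satisfy $\arg\alpha(v)\in(0,\pi)$, and let $\oP=M\oN$ be its opposite. Put
\[
Q=\theta(P),\qquad U=\oN\cap\theta(N),\qquad N'=\oN\cap\theta(\oN).
\]
The roots of $U$ have arguments in $(\pi,\pi+2\pi/n)$, so they represent the $\theta$-orbits in $\Sigma$. The roots of $N'$ have arguments in $(\pi+2\pi/n,2\pi)$. Multiplication $U\times N'\to\oN$ is bijective, and
\[
\fg=\fu\oplus\fm\oplus\fn\oplus\fn'.
\]
We call $U\tM$ the \emph{slice}. We also fix $a\in A_M$ with $|\alpha(a)|<1$ for all roots $\alpha$ of $N$.

\begin{lem}\label{finiteorder}
If $s\in U$ and $\tm\in\tM$ satisfy $(s\tm)^n=1$, then $s=1$.
\end{lem}

\begin{proof}
We have $(s\tm)^n=s_0s_1\cdots s_{n-1}\tm^n$, where $s_i=\tm^is\tm^{-i}\in\theta^i(U)$. The roots of $\theta^i(U)$ have arguments between $\pi+2\pi i/n$ and $\pi+2\pi(i+1)/n$. Hence $s_i\in N'$ for $1\leq i\leq n/2-1$, and $s_i\in N$ for $i\geq n/2$. If $n$ is odd, the remaining factor $s_{(n-1)/2}$ lies in $N'N$.

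Thus $1\in sN'NM$. Multiplication is injective on $U\times N'\times N\times M$, so $s=1$.
\end{proof}

\section{Haar measures}\label{measures}

\subsection{Measures on centralizers}

Fix Haar measures on $G$ and $M$. They give measures on $\fg$, $\fm$ and $\fq$. Choose measures on the spaces $\fg_\alpha$ that are permuted by $\theta$ and whose product is the measure on $\fq$. These give measures on $N$, $U$, $N'$ and similar groups through the exponential map.

Let $x=\theta m\in\tM$. Let $H\in\fa_M$ be the image of $m$ under the Harish-Chandra map, so that $\Ad(m)$ scales the measure on $\fg_\alpha$ by $e^{d_\alpha\alpha(H)}$. There is a unique $b\in\fa_M$ with $\theta^{-1}b-b=H$. Let $\vol_x$ be the measure on $\fg_\alpha$ multiplied by $e^{-d_\alpha\alpha(b)}$.

The measures $\vol_x$ are permuted by $\Ad(x)$, and their product is still the measure on $\fq$. The sum of $d_\alpha\alpha$ over the roots of $U$ is $\theta\rho_P-\rho_P$, and its value at $b$ is $\rho_P(H)$. Hence
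\begin{equation}\label{scale}
\vol_{\theta m}=\delta_P(m)^{-1/2}\vol\quad\text{on }\fu.
\end{equation}

Suppose now that $x^n=1$. For any set $\Sigma'$ of representatives of the $\theta$-orbits in $\Sigma$, the projection from the fixed space $\fq^x$ to $\bigoplus_{\alpha\in\Sigma'}\fg_\alpha$ is an isomorphism. We give $\fq^x$ the pull-back of $\vol_x$. This does not depend on $\Sigma'$. Any other $\Ad(x)$-invariant family of measures with the same product gives the same result.

Let $C\subset\tG$ be a $G$-conjugacy class of elements with $x^n=1$. Choose Haar measures on the centralizers $G_x$, for $x\in C$, compatibly with conjugation. For $x\in C\cap\tM$ we have $\fg^x=\fm^x\oplus\fq^x$, so we obtain a Haar measure on $M_x$. Put
\[
O_C(h)=\int_{G_x\backslash G}h(g^{-1}xg)\,dg,\qquad
O_C^M(f)=\sum_{x'}\int_{M_{x'}\backslash M}f(m^{-1}x'm)\,dm.
\]
Here $x'$ runs over the finitely many $M$-classes in $C\cap\tM$.

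\subsection{Canonical measures}

The canonical measure on a reductive group is obtained from a Chevalley volume form of its split form and the self-dual measure on the field. See the correction to \cite{HII08}, or \cite[\S1.1]{BP25}.

\begin{lem}\label{canonical}
In the setting of the introduction, give $G$ and $M$ the canonical measures for $(E,\psi_E)$. If $G_x$ has the canonical measure for $(F,\psi)$, then so does $M_x$.
\end{lem}

\begin{proof}
The quotient $\omega$ of the two Chevalley forms is a volume form on $\fq\otimes_E\overline F$. It defines the measure on the $E$-space $\fq$. It also defines the quotient of the canonical measures on the $F$-form $\fq^x$.

Take an $E$-basis $e_1,\dots,e_d$ of $\fu$ consisting of root vectors. Let $c$ be the value of $\omega$ on the basis $(\Ad(x)^ie_k)_{i,k}$ of $\fq$. In these coordinates the measure on $\fq$ is $|c|_E=|c|_F^n$ times the product of the self-dual measures. Hence the measure we have put on $\fq^x\cong E^d$ is $|c|_F$ times the self-dual measure.

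The isomorphism $E^d\cong\fq^x$ is $(t_k)\mapsto\sum_{i,k}\theta^i(t_k)\Ad(x)^ie_k$. Let $(b_j)$ be an $F$-basis of $E$. In the resulting $F$-coordinates, $\omega$ gives the density $|c|_F\,|\det(\theta^ib_j)|_F^d$. The self-dual measure on $E$ has density $|\det(\theta^ib_j)|_F$. So the two measures on $\fq^x$ agree.
\end{proof}

\section{Intertwining operators and twisted characters}\label{twisted}

\subsection{Plancherel measures}

We refer to \cite[\S\S IV, V.2]{Wal03} for this subsection. Let $\sigma$ be an irreducible supercuspidal representation of $M$. For parabolic subgroups $P_1,P_2$ with Levi subgroup $M$, let $I_{P_1}(\sigma)$ be the normalized induction. The operator
\[
(J_{P_2|P_1}v)(g)=\int_{N_2\cap\oN_1}v(ug)\,du
\]
is rational in the unramified twists of $\sigma$. The Plancherel measure is defined by $J_{P|\oP}J_{\oP|P}=\mu(\sigma)^{-1}$. It is a product of rank one factors $\mu_\alpha(\sigma)=\mu_{-\alpha}(\sigma)$ over the reduced roots of $N$.

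We call $\sigma$ \emph{non-singular} if all the operators $J_{P_2|P_1}$ are regular and invertible at $\sigma$. This condition is Zariski open and $W(M)$-invariant. For unitary $\sigma$ it is equivalent to $\mu(\sigma)\neq0$, and then all $\mu_\alpha(\sigma)$ are positive.

In that case we give $I_{P_1}(\sigma)$ the inner product $\int_{\oN_1}(v(u),v'(u))\,du$, linear in the first variable. We put
\[
R_{P_2|P_1}=\prod_\alpha\mu_\alpha(\sigma)^{1/2}\cdot J_{P_2|P_1},
\]
where $\alpha$ runs over the reduced roots of $N_2\cap\oN_1$. These operators are unitary, and $R_{P_3|P_2}R_{P_2|P_1}=R_{P_3|P_1}$.

Suppose that $\tau$ is unitary, non-singular and $\theta$-invariant. Then $\mu_{\theta\alpha}(\tau)=\mu_\alpha(\tau)$. The product of $\mu_\alpha(\tau)^{1/2}$ over the reduced roots of $U$ is therefore $\mu(\tau)^{1/n}$. This gives
\begin{equation}\label{nthroot}
J_{\oQ|Q}R_{Q|P}=\mu(\tau)^{-1/2}R_{\oQ|P}=\mu(\tau)^{-1/n}J_{\oQ|P}\quad\text{on }I_P(\tau).
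\end{equation}

\subsection{Asymptotics of matrix coefficients}

We use Casselman's pairing in the uniform form given by Bernstein's stabilization theorem \cite[\S VI.9]{Ren10}. Let $K'\subset G$ be a compact open subgroup, and let $\Omega\subset M$ be compact. There is $k_0$ with the following property. For all admissible $\pi$, all $K'$-fixed vectors $v\in\pi$ and $v'\in\pi^\vee$, and all $m\in\Omega a^k$ with $k\geq k_0$,
\begin{equation}\label{casselman}
\langle\pi(m)v,v'\rangle=\delta_P(m)^{1/2}\langle\pi_P(m)v_P,v'_{\oP}\rangle.
\end{equation}
Here $\pi_P$ is the normalized Jacquet module, and $v_P$ is the image of $v$ in it.

Let $\sigma$ be unitary and non-singular, and let $\pi=I_P(\sigma)$. Fix a set $\cW\subset N_G(M)$ of representatives of $W(M)$ containing $1$. For $w\in\cW$, let $\cJ_w\colon I_P(\sigma)\to I_P(w\sigma)$ be left translation by $w$ followed by $J_{P|wP}$, scaled by a positive number so as to be unitary. The next lemma is a form of Harish-Chandra's formula for the constant term (cf.\ \cite[\S V.1]{Wal03}).

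\begin{lem}\label{asymp}
For $v,v'\in\pi^{K'}$ and $m$ as in \eqref{casselman}, we have
\[
(\pi(m)v,v')=\delta_P(m)^{1/2}\sum_{w\in\cW}\bigl((w\sigma)(m)(\cJ_wv)(1),\,(J_{\oP|P}\cJ_wv')(1)\bigr).
\]
\end{lem}

\begin{proof}
Both sides are continuous under unitary unramified twists of $\sigma$, and $k_0$ is uniform. So we may assume that the central characters of the $w\sigma$ are distinct.

Then $\pi_P$ and $\pi_{\oP}$ are both isomorphic to $\bigoplus_ww\sigma$. The projections are $v\mapsto(\cJ_wv)(1)$ and $v'\mapsto(J_{\oP|P}\cJ_wv')(1)$ respectively. By \eqref{casselman}, the formula holds with some constant in front of each term.

Replacing $\sigma$ by $w\sigma$, it suffices to find the constant for $w=1$. Take $v'$ supported in $P\oN$. For large $k$,
\[
(\pi(m)v,v')=\delta_P(m)^{1/2}\int_{\oN}(\sigma(m)v(m^{-1}um),v'(u))\,du
=\delta_P(m)^{1/2}\bigl(\sigma(m)v(1),(J_{\oP|P}v')(1)\bigr).
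\]
Hence the constant is $1$.
\end{proof}

\subsection{Twisted characters}

Let $\sigma$ be unitary and non-singular. Let $y\in\tG$ normalize $M$. Suppose that a unitary operator $\widetilde\sigma(y)$ satisfies $\widetilde\sigma(y)\sigma(m)\widetilde\sigma(y)^{-1}=\sigma(ymy^{-1})$. Define $L_y\colon I_P(\sigma)\to I_{yP}(\sigma)$ by
\[
(L_yv)(g)=\widetilde\sigma(y)v(y^{-1}gy).
\]
There is a unique unitary extension $\tpi$ of $\pi=I_P(\sigma)$ to $\tG$ such that $\tpi(y)$ is a positive multiple of $R_{P|yP}L_y$. For $y=\theta$ the multiple is $1$.

We write $\Theta_{\ttau}$ for the character obtained from $(\tau,\theta)$. Any parabolic subgroup with Levi subgroup $M$ gives the same character. The map $\cJ_w$ carries the extension attached to $(\sigma,y)$ to a scalar multiple of the extension attached to $(w\sigma,wyw^{-1})$.

More generally, Waldspurger \cite[\S2]{Wal18} attaches a tempered character $\Theta_t$ of $\tG$ to each triplet $t=(M',\sigma,r)$. Here $\sigma$ is a square-integrable representation of a Levi subgroup $M'$, and $r$ lies in the twisted $R$-group. The character is defined up to a scalar of absolute value $1$, and it may be zero.

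If $M'=M$ and $\sigma$ is supercuspidal and non-singular, then $r$ is a coset $yM$, and $\Theta_t$ is the character defined above. Since $\fa_G^\theta=0$, this triplet is elliptic if and only if $\fa_M^y=0$.

We use the following twisted form of Arthur's theorem \cite{Art93}.

\begin{thm}[{\cite[\S2.12, Th\'eor\`emes 5.5 and 7.2]{Wal18}}]\label{wald}
Suppose that $h\in C_c^\infty(\tG)$ satisfies $\Theta_t(h)=0$ for all non-elliptic triplets $t$. Then $h$ is cuspidal. For every elliptic strongly regular $\delta\in\tG$,
\[
\int_Gh(g^{-1}\delta g)\,dg=\sum_t\frac{\Theta_t(h)\,\overline{\Theta_t(\delta)}}{\#W_t\cdot|\det(1-r\mid\fa_{M'})|}.
\]
The sum is over the conjugacy classes of elliptic triplets, and $W_t$ is the stabilizer of $t$ in $W(M')$.
\end{thm}

\section{Orbital integrals on the slice}\label{slice}

Let $\Lambda\subset\fg$ be a $\Z_p$-lattice that is the sum of its intersections with $\fm$ and the $\fg_\alpha$. We require that $[\Lambda,\Lambda]\subset p^2\Lambda$. We also require that $\exp$ identify $\Lambda$, with the Campbell--Hausdorff law, with a compact open subgroup of $G$. Such lattices exist, and their conjugates under $A_M$ have the same properties.

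Put $K_j=\exp(p^j\Lambda)$. This is a normal subgroup of $K_0$, and its cosets correspond to the cosets of $p^j\Lambda$. It has Iwahori decompositions with respect to $U$, $M$, $N$ and $N'$. When $K=K_j$, we write $K_M=K\cap M$, $K_U=K\cap U$, and so on.

For a compact open subset $Y$ of $\tG$ or $\tM$, let $e_Y$ be its characteristic function divided by its volume. We call $\tm\in\tM$ \emph{positive} if
\[
\Ad(\tm)(\Lambda\cap\fn)\subset p\Lambda\quad\text{and}\quad\Ad(\tm)^{-1}(\Lambda\cap\fn')\subset p\Lambda.
\]
The group $\theta^{-1}(N')$ lies in $\oN$. So for compact $\Omega\subset M$, all elements of $\theta\Omega a^k$ are positive once $k$ is large.

Fix a positive element $\tm$. Write $X\in\Lambda$ as $X=Y+Z+A+B$ according to $\fg=\fu\oplus\fm\oplus\fn\oplus\fn'$. Put $c_X=\exp(A)\exp(\Ad(\tm)^{-1}B)\in K_0$, and define $\Psi(X)\in\Lambda$ by
\begin{equation}\label{Psi}
\exp(\Psi(X))\,\tm=c_X\cdot\exp(Y)\exp(Z)\,\tm\cdot c_X^{-1}.
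\end{equation}

\begin{lem}\label{hensel}
The map $\Psi\colon\Lambda\to\Lambda$ is bijective, and it permutes the cosets of $p^i\Lambda$ for every $i\geq0$.
\end{lem}

\begin{proof}
The element $\exp\Psi(X)$ is the product of the exponentials of
\[
A,\quad\Ad(\tm)^{-1}B,\quad Y,\quad Z,\quad-B,\quad-\Ad(\tm)A.
\]
By positivity and the Campbell--Hausdorff formula,
\[
\Psi(X)=Y+Z+A-B+pR(X),
\]
where $R$ is a power series with $\Z_p$-coefficients that converges on $\Lambda$. Therefore $X\equiv X'$ modulo $p^i\Lambda$ if and only if $\Psi(X)\equiv\Psi(X')$ modulo $p^i\Lambda$. Each $\Lambda/p^i\Lambda$ is finite and $\Lambda$ is compact, so the lemma follows.
\end{proof}

\begin{prop}\label{geometric}
Let $C\subset\tG$ be a conjugacy class of elements with $x^n=1$. Let $\tm=\theta m$ be positive, let $s\in U\cap K_0$, and let $K=K_j$. Then
\[
O_C(e_{Ks\tm})=
\begin{cases}
\delta_P(m)^{1/2}\vol(K_U)^{-1}\,O_C^M(e_{K_M\tm})&(s\in K),\\
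0&(s\notin K).
\end{cases}
\]
\end{prop}

\begin{proof}
Let $Y\in\Lambda\cap\fu$ and $Z\in\Lambda\cap\fm$. By Lemma \ref{hensel}, every element of $K_i\exp(Y)\exp(Z)\tm$ is conjugate to some $\exp(Y')\exp(Z')\tm$ with $Y'\equiv Y$ and $Z'\equiv Z$ modulo $p^i\Lambda$. By Lemma \ref{finiteorder}, this coset can meet $C$ only if $Y\in p^i\Lambda$ and $(K_i\cap M)\exp(Z)\tm$ meets $C$. This settles the case $s\notin K$.

Now let $s=1$. Let $\nu$ and $\nu^M$ be the measures on $C$ and $C\cap\tM$ that define $O_C$ and $O_C^M$. For $i\geq j$, decompose $K\tm$ into cosets of $K_i$ by means of $\Psi$. Each $c_X$ normalizes $K_i$ and preserves $\nu$. So \eqref{Psi} and the first paragraph give
\begin{equation}\label{count}
\nu(C\cap K\tm)=p^{(i-j)d}\sum_x\nu(C\cap K_ix),\qquad d=\dim_{\Q_p}(\fn\oplus\fn').
\end{equation}
Here we take one point $x\in C$ from each coset of $K_i\cap M$ in $K_M\tm$ that meets $C$.

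We take $i$ large and apply the inverse function theorem, uniformly for $x$ in the compact set $C\cap K_M\tm$. It shows that $\nu(C\cap K_ix)$ is the volume of
\[
\{X\in\fg/\fg^x\mid(1-\Ad x)X\in p^i\Lambda\}.
\]
This lattice is the product of a lattice in $\fm/\fm^x$ and a lattice in $\fq/\fq^x$. The first factor has volume $\nu^M(C\cap(K_i\cap M)x)$.

To find the second factor, note that $x$ is positive. Hence
\[
(Y,A,B)\longmapsto Y+(1-\Ad x)(A+\Ad(x)^{-1}B)
\]
is an automorphism of $\Lambda\cap\fq$. Moreover $\fu\cap(1-\Ad x)\fq=0$, because $\sum_{k=0}^{n-1}\Ad(x)^k$ is injective on $\fu$. So the second factor is the image of
\[
p^i(\Lambda\cap\fn)\oplus\Ad(x)^{-1}p^i(\Lambda\cap\fn').
\]

The roots missing from $\fn\oplus\theta^{-1}\fn'$ are those with argument in $(2\pi-2\pi/n,2\pi)$, and they represent the $\theta$-orbits. By the definition of the measure on $\fq^x$, the second factor therefore has volume
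\[
\vol_x(p^i\Lambda\cap\fn)\cdot\vol_x(p^i\Lambda\cap\fn').
\]
Since $\vol_x=\vol_{\tm}$, the equality \eqref{count} becomes
\[
\nu(C\cap K\tm)=\vol_{\tm}(K_N)\vol_{\tm}(K_{N'})\cdot\nu^M(C\cap K_M\tm).
\]
We divide by $\vol(K)=\vol_{\tm}(K_U)\vol(K_M)\vol_{\tm}(K_N)\vol_{\tm}(K_{N'})$ and apply \eqref{scale}.
\end{proof}

\section{Pseudo-coefficients}\label{pseudo}

Let $(\tau,\cE)$ be an irreducible, non-singular, supercuspidal representation of $M$ with a unitary extension $\ttau$ to $\tM$. Put $D=|\det(1-\theta\mid\fa_M)|$. This section proves the following theorem.

\begin{thm}\label{pseudothm}
There are cuspidal functions $h\in C_c^\infty(\tG)$ and $f\in C_c^\infty(\tM)$ with the following properties.
\begin{enumerate}
\item $O_C(h)=O_C^M(f)$ for every conjugacy class $C\subset\tG$ of elements with $x^n=1$.
\item For elliptic strongly regular $\delta\in\tM$,
\[
\int_Mf(m^{-1}\delta m)\,dm=D^{-1}\,\overline{\tr\ttau(\delta)}.
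\]
\item For elliptic strongly regular $\delta\in\tG$,
\[
\int_Gh(g^{-1}\delta g)\,dg=D^{-1}\mu(\tau)^{-1/n}\,\overline{\Theta_{\ttau}(\delta)}.
\]
\end{enumerate}
\end{thm}

Let $X(M)$ be the complex torus of unramified characters of $M$. Put $\tau_\chi=\tau\otimes\chi$, and let $\cO$ be the variety of isomorphism classes of the $\tau_\chi$. Fix a unit vector $e\in\cE$, and put $e_0=\ttau(\theta)^{-1}e$.

\subsection{Separating the Bruhat cells}

For $w\in N_G(M)$ and $v\in I_P(\sigma)$, put
\[
\lambda_w(v)=(J_{w\oQ|P}\,v)(w).
\]
In the range of convergence this is an integral of $v$ along the cell $Pw\oQ$. It is invariant under $\theta(\oN)$, and it is $M$-equivariant up to a modulus character and conjugation by $w$.

We regard $C_c^\infty(\oN,\cE)$ as a subspace of every $I_P(\tau_\chi)$. For $v$ in this subspace, put
\[
v^\flat(s)=\int_{N'}v(su)\,du\qquad(s\in U).
\]
Each $\lambda_w$ is $N'$-invariant, so $\lambda_w(v)$ depends only on $v^\flat$. Also $\lambda_1(v)=v^\flat(1)$.

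\begin{lem}\label{separate}
There are a regular function $q$ on $X(M)$ with $q(1)=1$, and a regular map $\chi\mapsto v_\chi$ to a finite-dimensional subspace of $C_c^\infty(\oN,\cE)$, such that in $I_P(\tau_\chi)$ we have
\[
\lambda_1(v_\chi)=q(\chi)e,\qquad\lambda_w(v_\chi)=0\quad(w\notin M).
\]
\end{lem}

\begin{proof}
Let $\cW_0$ be the set of $w\in\cW$ whose cell $Pw\oQ$ lies in the open set $P\oN\,\oQ$. It contains $1$. The other $\lambda_w$ vanish on $C_c^\infty(\oN,\cE)$. We claim that at $\chi=1$ the map
\[
(\lambda_w)_{w\in\cW_0}\colon C_c^\infty(\oN,\cE)\to\cE^{\cW_0}
\]
is surjective.

A vector supported in $P\oN\,\oQ$ is a sum of $\theta(\oN)$-translates of vectors supported in $P\oN$. So we may use all such vectors. Distinct elements of $\cW$ give distinct cells. Given $w\in\cW_0$, consider vectors supported in a small neighbourhood of $Pw$ in $P\backslash G$. On them $\lambda_w$ takes every value in $\cE$. They are killed by every other $\lambda_{w'}$ with $\dim Pw'\oQ\leq\dim Pw\oQ$. The claim follows by triangularity.

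Let $K^0\subset M$ be a compact open subgroup that fixes $e$. Its action on $C_c^\infty(\oN,\cE)$ does not depend on $\chi$. On the $K^0$-invariants we obtain a map to the finite-dimensional space $\bigoplus_{w\in\cW_0}\cE^{wK^0w^{-1}}$. This map is rational in $\chi$, and it is regular and surjective at $\chi=1$.

Restrict it to a subspace on which it is bijective at $\chi=1$. Solve for the vector with component $e$ at $w=1$ and $0$ elsewhere, and clear the denominators.
\end{proof}

We may multiply $v_\chi$ and $q$ by any regular function that takes the value $1$ at $\chi=1$. We use this to arrange two more properties.
\begin{enumerate}
\item[(a)] $q(\chi)=0$ whenever $\chi\neq1$ and $\tau_\chi$ is $\theta$-invariant. There are finitely many such $\chi$, since $\fa_M^\theta=0$.
\item[(b)] $v_\chi$ is divisible by $z(\tau_\chi)^{\#W(M)}$. Here $z$ is a regular function on $\cO$ that vanishes at all singular points, is real at the unitary points, and satisfies $z(\tau)=1$.
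\end{enumerate}

\subsection{The functions $h$ and $f$}

For $s\in U$, define the wave packet
\[
\Phi_s(m)=\int\bigl(e_0,\,\tau_\chi(m)v_\chi^\flat(s)\bigr)\,d\chi,
\]
where the integral is over the unitary $\chi\in X(M)$. Since $\tau$ is supercuspidal, $(s,m)\mapsto\Phi_s(m)$ lies in $C_c^\infty(U\times M)$. Each $\Phi_s$ belongs to the Bernstein component of $\cO$.

By the Plancherel formula for $M$, we can normalize $d\chi$ so that for unitary $\sigma\in\cO$
\begin{equation}\label{packet}
\sigma(\Phi_s)e'=\sum_{\chi:\ \tau_\chi\cong\sigma}\bigl(e',\iota_\chi v_\chi^\flat(s)\bigr)\,\iota_\chi e_0.
\end{equation}
Here $\iota_\chi\colon\tau_\chi\to\sigma$ is a unitary isomorphism.

We now make three choices, in the following order.
\begin{enumerate}
\item Conjugate $\Lambda$ by a power of $a$, so that all $v_\chi^\flat$ are supported in $U\cap K_0$.
\item Choose $K=K_j$ so small that all $v_\chi^\flat$ are right $K_U$-invariant with values in $\cE^{K_M}$, and that $K_M$ fixes $e$.
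\item Multiply $v_\chi$ by $\chi(a)^{-k}$. This translates the support of every $\Phi_s$ by $a^k$. Take $k$ so large that, for $m$ in these supports, $\theta m$ is positive and \eqref{casselman} holds with $K'=K\cap\theta^{-1}(K)$.
\end{enumerate}
Finally we put
\[
f(\theta m)=\Phi_1(m),\qquad
h=\int_U\int_M\Phi_s(m)\,\delta_P(m)^{-1/2}\,e_{Ks\theta m}\,dm\,ds.
\]

The function $f$ is left $K_M$-invariant, and $\Phi_s=\Phi_1$ for $s\in K_U$. So Proposition \ref{geometric} gives part (1) of Theorem \ref{pseudothm}.

We have $v_\chi^\flat(1)=q(\chi)e$. By \eqref{packet} and (a),
\[
\tr\ttau(f)=(\ttau(\theta)e_0,e)=1.
\]
For the same reasons, $f$ acts by zero on every tempered representation of $\tM$ that is irreducible on $M$ and does not extend $\tau$. So Theorem \ref{wald} for $\tM$ gives part (2).

\subsection{The traces of $h$}

Let $\tpi$ be a unitary extension to $\tG$ of a tempered representation $\pi$ of finite length. Put $A=\tpi(\theta)$, and let $(v_i)$ be an orthonormal basis of $\pi^K$. Then
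\begin{equation}\label{trace}
\tr\tpi(h)=\int_U\int_M\Phi_s(m)\delta_P(m)^{-1/2}\sum_i\bigl(\pi(m)v_i,\,A^{-1}\pi(s)^{-1}v_i\bigr)\,dm\,ds.
\end{equation}
The vectors $v_i$ and $A^{-1}\pi(s)^{-1}v_i$ are fixed by $K'$, because $s$ normalizes $K$.

\begin{lem}\label{support}
Let $t=(M',\sigma',r)$ be a triplet with $\Theta_t(h)\neq0$. Then $(M',\sigma')$ is conjugate to $(M,\sigma)$ for some unitary non-singular $\sigma\in\cO$.
\end{lem}

\begin{proof}
By \eqref{trace} and \eqref{casselman}, some irreducible constituent $\pi$ of the induced representation satisfies $\pi_P(\Phi_s)\neq0$ for some $s$. So the cuspidal support of $\pi$ contains some $\sigma\in\cO$.

The module $\pi_P$ has length at most $\#W(M)$, and its constituents are Weyl conjugates of $\sigma$. By (b), each $\Phi_s$ is a multiple of the element $z^{\#W(M)}$ of the Bernstein center of $M$. Hence $\sigma$ is non-singular.

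There is $w$ such that $\pi$ embeds in $I_P(w\sigma)$, and $I_P(w\sigma)\cong I_{\oP}(w\sigma)$. Thus $w\sigma$ is a quotient of both $\pi_P$ and $\pi_{\oP}$. Casselman's criterion for temperedness now shows that $\sigma$ is unitary. The lemma follows from the uniqueness of the square-integrable support of $\pi$.
\end{proof}

\begin{lem}\label{traces}
Let $t=(M,\sigma,yM)$, with $\sigma\in\cO$ unitary and non-singular. Then $\Theta_t(h)=0$ unless $t$ is conjugate to $t_0=(M,\tau,\theta M)$. If $\Theta_{\ttau}\neq0$, then
\[
\Theta_{\ttau}(h)=\#W_{t_0}\cdot\mu(\tau)^{-1/n}.
\]
\end{lem}

\begin{proof}
For $\pi=I_P(\sigma)$ and $A=\tpi(\theta)$, put $\ell(v)=(J_{\oP|P}A^{-1}v)(1)$ and
\[
S(\sigma,A)=\int_U\sum_i\bigl(\sigma(\Phi_s)v_i(1),\,\ell(\pi(s)^{-1}v_i)\bigr)\,ds.
\]
By \eqref{trace} and Lemma \ref{asymp},
\begin{equation}\label{sumw}
\tr\tpi(h)=\sum_{w\in\cW}S(w\sigma,\,\cJ_wA\cJ_w^{-1}).
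\end{equation}
The terms with $w\sigma\notin\cO$ vanish. So we only have to compute $S(\sigma,A)$ for $\sigma\in\cO$.

\emph{Step 1: we express $S(\sigma,A)$ through the $v_\chi$.} Choose the basis $(v_i)$ adapted to the double cosets in $P\backslash G/K$. Only the vectors supported in $PK=PK_{\oN}$ contribute. These are the functions $v_{e'}=e'\cdot1_{K_{\oN}}$ on $\oN$, with $e'$ fixed by $K_M$. Their norms are given by $\|v_{e'}\|^2=\vol(K_{\oN})\|e'\|^2$. By \eqref{packet},
\[
S(\sigma,A)=\sum_{\chi:\ \tau_\chi\cong\sigma}\bigl(\iota_\chi e_0,\,\ell(\iota_\chi v'_\chi)\bigr),
\qquad
v'_\chi=\frac1{\vol(K_{\oN})}\int_U\pi(s)^{-1}v_{v_\chi^\flat(s)}\,ds.
\]
The function $\pi(s)^{-1}v_{e'}$ equals $e'$ on $K_{\oN}s=sK_UK_{N'}$ and vanishes elsewhere on $\oN$. Since $v_\chi^\flat$ is right $K_U$-invariant, we get $(v'_\chi)^\flat=v_\chi^\flat$.

\emph{Step 2: we identify $\ell$.} Write $y=u\theta$ with $u\in N_G(M)$. Then $A^{-1}=\tpi(y)^{-1}\pi(u)$ and $y\oP=u\oQ$. Up to non-zero scalars,
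\[
J_{\oP|P}\,\tpi(y)^{-1}=L_y^{-1}J_{y\oP|yP}R_{yP|P}=L_y^{-1}J_{u\oQ|P}.
\]
Hence $\ell$ is a scalar multiple of $\widetilde\sigma(y)^{-1}\lambda_u$. By Lemma \ref{separate}, $S(\sigma,A)=0$ unless $u\in M$.

If $u\in M$, then $\sigma$ is $\theta$-invariant. By (a) only $\chi=1$ can contribute, and so $S(\sigma,A)=0$ unless $\sigma\cong\tau$. Together with \eqref{sumw}, this proves the first assertion.

\emph{Step 3: we compute the remaining terms.} Let $\sigma=\tau$ and $A=R_{P|Q}L_\theta$. By \eqref{nthroot}, we have $\ell=\mu(\tau)^{-1/n}\,\ttau(\theta)^{-1}\lambda_1$. Therefore
\[
S(\tau,A)=\mu(\tau)^{-1/n}(e_0,\ttau(\theta)^{-1}e)=\mu(\tau)^{-1/n}.
\]

The non-zero terms of \eqref{sumw} are those with $w\in W_{t_0}$. For such $w$, identify $w\tau$ with $\tau$. Then $\cJ_wA\cJ_w^{-1}=\varepsilon_wA$ for a scalar $\varepsilon_w$. So $\tpi$ is isomorphic to $\varepsilon_w\tpi$, and $\Theta_{\ttau}=\varepsilon_w\Theta_{\ttau}$. If $\Theta_{\ttau}\neq0$, every $\varepsilon_w$ equals $1$, and the second assertion follows.
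\end{proof}

The triplet $t_0$ is elliptic. By Lemmas \ref{support} and \ref{traces}, Theorem \ref{wald} applies to $h$, and only $t_0$ contributes to the sum. This gives part (3), also when $\Theta_{\ttau}=0$. The proof of Theorem \ref{pseudothm} is complete.

\begin{rem}
Theorem \ref{pseudothm} is not limited to base change. It applies to $\mathrm{GL}_N$ over a quaternion algebra, with $\theta(g)={}^t(g^*)^{-1}$ and $M$ block diagonal. The centralizers $G_x$ are then quaternionic unitary groups. The factor $\mu(\tau)^{1/2}$ is the absolute value of a product of Rankin--Selberg $\gamma$-factors, and it plays the part of the standard $\gamma$-factor in \cite{Kak20}.
\end{rem}

\section{Formal degrees and base change}\label{bc}

We return to the setting of the introduction, with the canonical measures. Since $\fa_M^\theta=0$, the center of $M_0$ is anisotropic.

\begin{lem}\label{germ}
Let $\Theta$ be a virtual character of $\tG$, and let $h\in C_c^\infty(\tG)$. Suppose that
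\[
\int_Gh(g^{-1}\delta g)\,dg=\overline{\Theta(\delta)}
\]
for all elliptic strongly regular $\delta$. If $x^n=1$ and $C$ is the class of $x$, then $O_C(h)=\overline{\deg_x\Theta}$.
\end{lem}

\begin{proof}
Take an elliptic regular element $Y\in\fg^x$, and put $\delta_k=x\exp(p^{2k}Y)$ for large $k$. By Harish-Chandra descent, the integral at $\delta_k$ equals
\[
\int_{G_x}h_x(g^{-1}\exp(p^{2k}Y)g)\,dg
\]
for a function $h_x\in C_c^\infty(G_x)$ with $h_x(1)=O_C(h)$.

By the homogeneity of Shalika germs, this is a polynomial in $p^k$. By Rogawski's evaluation of the germ of the identity \cite{Rog81}, its constant term is
\[
(-1)^{r(G_x)}\deg(\mathrm{St}_{G_x})^{-1}O_C(h).
\]
By the local character expansion, $\Theta(\delta_k)$ is a polynomial in $p^k$ with constant term $c_x(\Theta)$. We compare the two constant terms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $h$ and $f$ from Theorem \ref{pseudothm}, and let $C$ be the class of $x$. By Lemma \ref{canonical}, the measures used in $O_C^M$ are the canonical ones. Applying Lemma \ref{germ} to $\tG$ and to $\tM$ gives
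\[
\overline{O_C(h)}=D^{-1}\mu(\tau)^{-1/n}\deg_x\Theta_{\ttau},\qquad
\overline{O_C^M(f)}=D^{-1}\sum_{x'}\deg_{x'}(\tr\ttau).
\]
The left-hand sides are equal by Theorem \ref{pseudothm}(1).
\end{proof}

We record two facts for later use. The first concerns untwisted degrees. Let $\Xi=\sum a_\pi\tr\pi$ be an elliptic tempered virtual character of $G_0(F)$, and define $\deg\Xi$ from its constant term at $1$. The untwisted forms of Theorem \ref{wald} and Lemma \ref{germ}, together with the Plancherel formula, give
\begin{equation}\label{untwisted}
\deg\Xi=\sum_{\pi\ \text{square-integrable}}a_\pi\deg\pi.
\end{equation}

The second fact counts the terms of Theorem \ref{main} for $x=\theta$. Let $\Gamma$ be the absolute Galois group of $F$.

\begin{lem}\label{classes}
The $M$-classes in $\tM$ that are $G$-conjugate to $\theta$ are parametrized by the finite abelian group
\[
\cD=\ker\bigl(H^1(F,M_0)\to H^1(F,G_0)\bigr).
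\]
Its order is $\#Z(\widehat M_0)^\Gamma/\#Z(\widehat G_0)^\Gamma$.
\end{lem}

\begin{proof}
These classes form the kernel of the map between the cohomology sets of $\Gal(E/F)$ with values in $M$ and in $G$. Over $E$ the group $M_0$ is a Levi subgroup, so $H^1(E,M_0)\to H^1(E,G_0)$ is injective. Hence every element of $\cD$ becomes trivial over $E$, and the two kernels agree.

Both centers are anisotropic. By \cite[Theorem 1.2]{Kot86}, the map $H^1(F,M_0)\to H^1(F,G_0)$ is dual to the inclusion of finite groups $Z(\widehat G_0)^\Gamma\subset Z(\widehat M_0)^\Gamma$. This gives the order.
\end{proof}

\section{The case of tori}\label{sectori}

\begin{proof}[Proof of Theorem \ref{tori}]
The rank one computation for $\mathrm{SL}_2(E)$ gives
\[
\mu_\alpha(\tau)=|\gamma(0,\tau\circ\alpha^\vee,\psi_E)|^2,
\]
which is non-zero because $\tau\circ\alpha^\vee\neq1$. Absolute values of $\gamma$-factors are invariant under induction. Hence
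\[
\mu(\tau)^{1/n}=\prod_{\alpha\bmod\theta}|\gamma(0,\Ind_{W_E}^{W_F}(\tau\circ\alpha^\vee),\psi)|.
\]

If $x'=t\theta$ has order $n$, then $t$ has norm $1$. So $\ttau(x')=1$ and $\deg_{x'}(\tr\ttau)=\vol(T(F))^{-1}$. The case of tori of \eqref{HII}, proved in \cite{HII08} and its correction, says that
\[
\vol(T(F))^{-1}=|\gamma(0,X^*(T)\otimes\C,\psi)|\big/\#\widehat T^\Gamma.
\]
By Lemma \ref{classes} we have $\#\cD=\#\widehat T^\Gamma$. So Theorem \ref{main} gives
\[
\deg_\theta\Theta_{\ttau}=|\gamma(0,\mathrm{ad}_\tau,\psi)|.
\]

It remains to descend to $G_0(F)$. Let $h$ be as in Theorem \ref{pseudothm}. By \cite[\S\S I.4.11--I.4.12]{MW16}, it has a base change transfer $h_0$ that is cuspidal and whose orbital integrals are constant on each elliptic stable class.

Consider an elliptic strongly regular norm with centralizer $T'$. Since $G_0$ is simply connected, its stable class contains $\#H^1(F,T')$ rational classes. The number of classes in $\tG$ with this norm is the same. So the orbital integral of $h_0$ is the average of those of $h$.

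By the untwisted form of Theorem \ref{wald}, the elliptic orbital integrals of $D\mu(\tau)^{1/n}h_0$ are the complex conjugate of an elliptic virtual character $\Xi$. By Theorem \ref{pseudothm}(3), $\Xi$ has property (1).

For small $Y$, the classes with norm $\exp(nY)$ are represented by the elements $\theta\exp(Y')$ with $Y'$ stably conjugate to $Y$. So $\Xi$ at $1$ and $\Theta_{\ttau}$ at $\theta$ have the same constant term. Property (2) now follows from \eqref{untwisted}.
\end{proof}

\begin{egn}
Let $G_0=\mathrm{SL}_2$ with $p$ odd, and let $q_F$ be the cardinality of the residue field. Let $E/F$ be unramified, and let $\psi$ have level zero. Let $\tau$ come from a depth-zero character of $T(F)$ of order greater than $2$. Then
\[
|\gamma(0,\mathrm{ad}_\tau,\psi)|=\frac{2}{1+q_F^{-1}}\cdot q_F.
\]
The corresponding $L$-packet has two members, each of formal degree $(q_F-1)/(1-q_F^{-2})$. The sum of these two degrees is the number above.
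\end{egn}

\section{The formal degree conjecture}\label{secfdc}

Let $\phi$ be a supercuspidal parameter of $G_0$. The group $W_F$ acts on $\hg$ through a finite quotient, and it has no non-zero fixed vector.

\begin{lem}\label{galois}
Suppose that $\hg_{\der}$ contains a character of $W_F$. Choose one of minimal order $n$, and let $W_E$ be its kernel. Put $\fc=\hg_{\der}^{\,W_E}$.
\begin{enumerate}
\item The space $\fc$ is the Lie algebra of a non-trivial torus. All eigenvalues on $\fc$ of a generator $\theta$ of $\Gal(E/F)$ are primitive $n$-th roots of unity.
\item Let $\widehat M$ be the centralizer of $\fc$. It is a proper Levi subgroup normalized by $\phi(W_F)$, and
\[
|\gamma(0,(\hg/\hm)|_{W_E},\psi_E)|=|\gamma(0,\hg/\hm,\psi)|^n\neq0.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $n\geq2$. The space $\fc$ is a non-zero sum of characters of $\Gal(E/F)$, and by minimality they all have order $n$. It is the Lie algebra of a reductive group. An automorphism of finite order of a non-zero semisimple Lie algebra has a non-zero fixed vector. Hence $[\fc,\fc]=0$, which proves (1).

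By (1), $\Gal(E/F)$ permutes the non-zero weights of $\fc$ on $\hg$ freely. So $\hg/\hm=\Ind_{W_E}^{W_F}\rho$ for some $\rho$. Its restriction to $W_E$ is the sum of the $n$ conjugates of $\rho$, and this gives the equality in (2). The value is non-zero because $W_E$ has no fixed vector in $\hg/\hm$.
\end{proof}

We now state what we assume about the local Langlands correspondence. We write $\Nm$ for the norm map of base change.

\begin{hyp}\label{hyp}
The following statements hold for the supercuspidal parameters $\phi$ of $G_0$, and likewise for its elliptic twisted Levi subgroups.
\begin{enumerate}
\item The packet $\Pi_\phi$ is parametrized by $\pi\mapsto\eta_\pi$ as in \cite{HII08}. The character $S\Theta_\phi=\sum_{\pi\in\Pi_\phi}\dim\eta_\pi\cdot\tr\pi$ is stable, and $\deg\pi/\dim\eta_\pi$ is constant on $\Pi_\phi$.
\item Let $E$ and $\widehat M$ be as in Lemma \ref{galois}. There are an $F$-subgroup $M_0\subset G_0$, which over $E$ is a Levi subgroup dual to $\widehat M$, and a supercuspidal parameter $\phi_0$ of $M_0$ that acts on $\hm$ as $\phi$ does. There are also finitely many irreducible supercuspidal representations $\tau_i$ of $M$, with unitary extensions $\ttau_i$, and scalars $a_i$, such that on elliptic strongly regular elements
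\begin{align}
\sum_ia_i\tr\ttau_i(m\theta)&=\chi(m)\,S\Theta_{\phi_0}(\Nm(m\theta)),\label{BCM}\\
\sum_ia_i\,\Theta_{\ttau_i}(\delta)&=c\cdot S\Theta_\phi(\Nm\delta).\label{BCG}
\end{align}
Here $|c|=1$, and $\chi$ is a $\theta$-invariant character of $(M_0/M_{0,\der})(E)$. Moreover,
\begin{equation}\label{langlands}
\mu(\tau_i)=|\gamma(0,(\hg/\hm)|_{W_E},\psi_E)|.
\end{equation}
\end{enumerate}
\end{hyp}

\begin{rem}
These are instances of the standard conjectures. The constancy in (1) is the consequence of the endoscopic character identities observed in \cite[\S9]{Sha90}. In (2), the $\tau_i$ are the $\theta$-invariant members of the packet of $\phi|_{W_E}$ on $M$. The identity \eqref{BCM} is Shintani's identity for $M_0$, where $\chi$ accounts for the $\chi$-data in the embedding of $L$-groups. The identity \eqref{BCG} is Shintani's identity for $G_0$, combined with the twisted local intertwining relation. Finally, \eqref{langlands} is Langlands' formula for the Plancherel measure. When $M_0$ is a torus, \eqref{BCM} and \eqref{langlands} are classical, and only \eqref{BCG} is conjectural.
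\end{rem}

The sum of $(\dim\eta_\pi)^2$ over $\Pi_\phi$ is $\#C_\phi/\#Z(\widehat G_0)^\Gamma$. So under Hypothesis \ref{hyp}(1), the conjecture \eqref{HII} for $\phi$ is equivalent to $\mathcal R(G_0,\phi)=1$, where
\[
\mathcal R(G_0,\phi)=\frac{\#Z(\widehat G_0)^\Gamma\cdot\deg S\Theta_\phi}{|\gamma(0,\hg,\psi)|}.
\]

\begin{proof}[Proof of Theorem \ref{fdc}]
(1) We show that $\mathcal R(G_0,\phi)=\mathcal R(M_0,\phi_0)$. As a representation of $\Gal(E/F)$, the space $(\fa_M/\fa_G)\otimes\C$ is dual to $\fc$. So $M$ is regular elliptic, by Lemma \ref{galois}(1) and the remark after Definition \ref{regular}. By \eqref{langlands} and Lemma \ref{galois}(2),
\[
\mu(\tau_i)^{1/n}=|\gamma(0,\hg/\hm,\psi)|\neq0.
\]
Hence Theorem \ref{main} applies to each $\ttau_i$.

We have $\Nm(\theta\exp Y)=\exp(nY)$. So the degree at $\theta$ of the character \eqref{BCG} is $c\deg S\Theta_\phi$.

Let $x'=m\theta$ represent an element of $\cD$. Elliptic tori transfer from $M_{x'}$ to $M_0$. The Steinberg representations of these two groups have the same formal degree \cite[Theorem 1]{Kot88}. So the degree at $x'$ of the character \eqref{BCM} is
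\[
\kappa(x')\deg S\Theta_{\phi_0},\qquad\kappa(x')=\chi(m)\,(-1)^{r(M_{x'})-r(M_0)}.
\]
Theorem \ref{main} now gives
\[
c\deg S\Theta_\phi=|\gamma(0,\hg/\hm,\psi)|\cdot\deg S\Theta_{\phi_0}\cdot\sum_{x'\in\cD}\kappa(x').
\]

The function $\kappa$ is a character of $\cD$. Its first factor comes from a character of $H^1(\Gal(E/F),(M_0/M_{0,\der})(E))$, and its second factor is a character by \cite{Kot83}. So the sum is $0$ or $\#\cD$.

Both degrees are positive by \eqref{untwisted}. Hence the sum is $\#\cD$, and $c=1$. By Lemma \ref{classes} and the multiplicativity of $\gamma$-factors, we obtain $\mathcal R(G_0,\phi)=\mathcal R(M_0,\phi_0)$.

(2) We use induction on the semisimple rank. For tori the conjecture is known \cite{HII08}. Otherwise, let $\mathfrak h\subset\hg_{\der}$ be the subalgebra fixed by the commutator subgroup of $W_F$. It is reductive of full rank, and it is a sum of characters of $W_F$. So (1) applies.

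The toral subalgebra $\fc\subset\mathfrak h$ lies in a Cartan subalgebra $\mathfrak t$ of $\mathfrak h$. Then $\mathfrak t$ is a Cartan subalgebra of $\hg_{\der}$ contained in $\hm$. So $\mathfrak t\cap\hm_{\der}$ is a Cartan subalgebra of $\hm_{\der}$ on which the commutator subgroup acts trivially. The induction hypothesis gives $\mathcal R(M_0,\phi_0)=1$, and hence $\mathcal R(G_0,\phi)=1$.
\end{proof}

\begin{egn}\label{jordan}
Let $F$ be a proper extension of $\Q_5$, and let $G_0$ be split of type $E_8$. There are parameters $\phi$ whose image is the Jordan subgroup $(\Z/5\Z)^3\subset E_8(\C)$. This subgroup is its own centralizer. In $\hg$, each of its $124$ non-trivial characters $\omega$ occurs twice.

Here $\fc$ is a Cartan subalgebra, and $M_0$ is a torus split by a cyclic extension of degree $5$. Under Hypothesis \ref{hyp}, every member $\pi$ of the packet satisfies
\[
\deg\pi=\frac1{125}\prod_{\omega\neq1}|\gamma(0,\omega\circ\phi,\psi)|^2.
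\]
The Jordan subgroups $(\Z/2\Z)^5\subset E_8(\C)$ and $(\Z/3\Z)^3\subset F_4(\C)$ are treated in the same way.
\end{egn}

\end{document}
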